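\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Dfi}{Definition}
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\p}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

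\begin{document}
\title{\textbf{Closed hypersurfaces with mean curvature prescribed by a continuous or critical Sobolev function}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be a closed Riemannian manifold of any dimension $n+1\geq 3$. Let $g$ be the sum of a continuous function and a function in $W^{1,p}(N)$, $p\geq (n+1)/2$, with no condition on its sign or its nodal set. We prove that $g$ is the mean curvature of a two-sided quasi-embedded hypersurface, closed up to a singular set of dimension at most $n-7$. For $p>(n+1)/2$ the hypersurface is of class $C^{1,\alpha}$. For $p\leq (n+1)/2$, in contrast, a generic $g\in W^{1,p}(N)$ is not the mean curvature of any compact quasi-embedded $C^{1,\alpha}$ hypersurface.

The construction is a mountain pass argument carried out directly on Caccioppoli sets. In the absence of non-trivial local minimisers, the sublevel sets of the energy just below the pass have two components, and we study a closest pair of sets, one in each component. Regularity comes from one-sided minimising properties of the limit. The stability inequality is applied only to minimal blow-ups.
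\end{abstract}

\tableofcontents

\section{Introduction}
This article is devoted to the following existence theorem. The prescribing function may change sign, and it may be nowhere differentiable, discontinuous or unbounded.

\begin{thm}\label{thm:existence}
Let $N$ be a closed connected Riemannian manifold of dimension $n+1$, $n\geq 2$, and let $g\in C^0(N)+W^{1,p}(N)$ with $p\geq \frac{n+1}{2}$. Then $N$ contains a non-empty quasi-embedded hypersurface $M$ with mean curvature $g\nu$, of area at most $C(N)+\int_N|g|$, such that $\overline M\setminus M=\emptyset$ if $n\leq 6$ and $\dim_{\mathcal H}(\overline M\setminus M)\leq n-7$ if $n\geq 7$.

If $p>\frac{n+1}{2}$, in particular if $g$ is continuous, then $M$ is the image of a two-sided immersion of class $W^{2,s}_{\rm loc}\subset C^{1,1-n/s}_{\rm loc}$ for some $s>n$, and $\overline M\setminus M$ is finite if $n=7$.
\end{thm}

The next theorem shows that for $n\leq 6$ the range $p>\frac{n+1}{2}$ in the second assertion is optimal, on every manifold.

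\begin{thm}\label{thm:sharp}
Let $N$ be as above and $1<p\leq\frac{n+1}{2}$. For every $g$ in a dense $G_\delta$ subset of $W^{1,p}(N)$, there is no compact quasi-embedded hypersurface with mean curvature $g\nu$ that is of class $C^{1,\alpha}$ for some $\alpha>0$.
\end{thm}

Sobolev functions are identified with their precise representatives, which are defined $\Hn$-a.e. For a Caccioppoli set $G$ we write $\mu_G=\Hn\res\p^\star G$ and $\p G=\spt\mu_G$, and $\nu_G$ is the inward unit normal. By Theorem~\ref{thm:sharp}, the endpoint exponent calls for a notion of hypersurface weaker than $C^{1,\alpha}$.

\begin{Dfi}[{\sc quasi-embedded hypersurface}]\label{def:qe}
Let $U\subset N$ be open. The set $G$ \emph{has mean curvature} $H\in L^1_{\rm loc}(\mu_G\res U)$ in $U$ if
$$\int\dv_{\p^\star G}X\,d\mu_G=-\int H\,X\cdot\nu_G\,d\mu_G\qquad\text{for all }X\in C^\infty_c(U;TN).$$
It is \emph{flat} in $U$ if, whenever $y_k\in\p G$, $y_k\to y\in U$ and $t_k\to0$, the dilations of $G$ about $y_k$ by $1/t_k$ subconverge to a half-space, with convergence of the perimeter measures and local Hausdorff convergence of the boundaries.

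Let $\mu$ be a Radon measure and $E$ a Caccioppoli set. A point of $\spt\mu$ is \emph{quasi-embedded} if it has a neighbourhood $U$ in which
$$\mu=\sum_{i=1}^m\mu_{E_i},\qquad \chi_E-\sum_{i=1}^m\chi_{E_i}\ \text{is constant},\qquad m\in\{1,2\},$$
for sets $E_i$ that are flat in $U$. The $\p E_i\cap U$ are the \emph{sheets}. A \emph{quasi-embedded hypersurface with mean curvature $g\nu$} is a relatively open dense subset $M$ of $\spt\mu$ consisting of such points, with every $E_i$ having mean curvature $g$. Its area is $\mu(M)$.
\end{Dfi}

\begin{oss}\label{oss:immersion}
By Reifenberg's theorem \cite{Rei} the sheets are embedded topological hypersurfaces. Two sheets do not cross, since either the $E_i$ or their complements are disjoint. If the sheets are $C^1$, they are therefore tangent with opposite normals wherever they meet. The pairs $(x,\nu_{E_i}(x))$ then form a manifold $S$. It does not depend on the local descriptions, since it contains $\nu_E(x)$ over a point of density one and both normals over a point of density two. The projection $S\to M$ is a two-sided immersion, and we recover the notion of quasi-embeddedness used in \cite{BW}. If $g\in C^{k,\alpha}$ with $k\geq0$ and $0<\alpha<1$, the immersion is $C^{k+2,\alpha}$ by Schauder theory.
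\end{oss}

\begin{oss}\label{oss:bounded}
The proof also covers every $g\in L^\infty(N)$. Such a function has no trace on a hypersurface, and the equation becomes $g_*\leq H\leq g^*$, where $g_*$ and $g^*$ are the essential lower and upper limits of $g$. All other conclusions of Theorem~\ref{thm:existence} hold, for every $s<\infty$. See Section~\ref{sub:subcritical}.
\end{oss}

\begin{oss}
The condition $n\geq2$ is necessary, since a closed hyperbolic surface has no closed curve of geodesic curvature $1$. The space $W^{1,(n+1)/2}$ is critical for the scaling of the equation. The function $g=(n+1)/\dist(\cdot,x_0)$ lies in $W^{1,p}$ for all smaller $p$, and for it the empty set is not even a local minimiser of the energy. We do not prove that $M$ can be chosen embedded. Also, Theorem~\ref{thm:sharp} makes no assertion about hypersurfaces with a singular set or with merely flat sheets.
\end{oss}

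\subsection{The role of inclusion in the proof of the main theorem}
We work with the energy
$$F(G)=P(G)-\int_Gg,\qquad P(G)=\mu_G(N),$$
on the space of Caccioppoli sets with the distance $|G\triangle G'|$. Its sublevel sets are compact, and it is submodular:
\begin{equation}\label{eq:submod}
F(G\cap G')+F(G\cup G')\leq F(G)+F(G').
\end{equation}
Both facts hold for any $g\in L^1$. Suppose that $F$ has no non-trivial local minimiser. Then every set with energy below the mountain pass level $W$ is connected, below $W$, to exactly one of $\emptyset$ and $N$. By \eqref{eq:submod} this alternative is monotone with respect to inclusion. So at the pass, an inward and an outward deformation that both lower the energy can never be joined below $W$. This restriction involves no derivative of $g$, and it takes the place of a Morse index bound.

\subsection{An outline of the proof}
The proof of Theorem~\ref{thm:existence} has three steps.
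\begin{itemize}
\item[{\sc step (i)}] We prove a regularity theorem for limits of sets that minimise under all inward modifications in a ball, and under arbitrary modifications of very small volume (Section~\ref{regularity}).
\item[{\sc step (ii)}] We take closest pairs $(A,B)$ between the two components of $\{F\leq\ell\}$. As $\ell\uparrow W$ they subconverge to a single set $E$ (Section~\ref{minmax}).
\item[{\sc step (iii)}] If perimeter is lost in this limit, {\sc step (i)} applies everywhere. Otherwise $E$ is a weak solution whose area cannot be reduced in two disjoint places at the same scale, and {\sc step (i)} is needed only where the multiplicity of a tangent is two (Section~\ref{proof}).
\end{itemize}
Theorem~\ref{thm:sharp} is proved in Section~\ref{sharp}. Two remarks on earlier work conclude the introduction.

\begin{oss}
For $g\equiv0$ existence is due to Almgren, Pitts \cite{Pit} and Schoen--Simon \cite{SS}. For $n\leq6$, Zhou--Zhu treated constant $g$ \cite{ZZ1} and generic smooth $g$ \cite{ZZ2}. Dey \cite{Dey} treated constant $g$ for $n\geq7$. The two results closest to Theorem~\ref{thm:existence} hold in every dimension. Bellettini--Wickramasekera \cite{BW} proved existence for non-negative Lipschitz $g$. Chambers--Dey--Liokumovich--Zhou--Zhu \cite{CDLZZ} recently proved it for smooth $g$ of arbitrary sign, and also in certain non-compact manifolds. The range $p>\frac{n+1}2$ appears in Sch\"atzle's work \cite{Sch} on limits of boundaries with prescribed mean curvature. Regularity of Reifenberg type at the critical exponent was obtained for minimisers by Ambrosio--Paolini \cite{AP}.
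\end{oss}

\begin{oss}
Playing off two disjointly supported deformations against each other is an idea of Almgren and Pitts. The use of inclusion in one-parameter min-max comes from Chambers--Liokumovich \cite{CL} and Chodosh--Liokumovich--Spolaor \cite{CLS}. The latter derive one-sided minimising properties and multiplicity at most two when $g\equiv0$, taking the Almgren--Pitts regularity as given. De~Philippis--De~Rosa--Li \cite{DDL} obtained area ratio bounds from nested sweepouts. One-sided minimisation near a double plane is central in White's work on mean convex flow \cite{Wh1}. The regularity of our minimal blow-ups rests on Wickramasekera's theorem \cite{Wic}.
\end{oss}

\section{The case of smooth $g$ and new difficulties when $g$ is rough}
The earlier constructions obtain compactness from the stability inequality, which contains the normal derivative of $g$. Their estimates degenerate along smooth approximations of a function that is not Lipschitz. Bounds on area and mean curvature are no substitute. Two sheets of mean curvature $g$, joined by many small necks, can converge to a minimal hypersurface with multiplicity two, and then the equation is lost (see \cite{Sch}).

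The task is thus to exclude necks without differentiating $g$. A catenoidal neck of size $r$ can be cut with a gain in area of order $r^n$, while the volume term changes by $o(r^n)$. So necks are incompatible with one-sided minimality. Lemma~\ref{lem:split} makes this precise, and the two sheets then pass to the limit separately.

At the endpoint $p=\frac{n+1}2$ the mean curvature lies only in $L^n$. The usual monotonicity formula and Allard's regularity theorem do not apply to the hypersurface itself, and we do not know that its tangent varifolds are cones. Until Section~\ref{sub:subcritical} we use these tools only on blow-ups.

\section{Preliminaries: prescribing functions, blow-ups and GMT results}\label{preliminaries}
Open geodesic balls are denoted by $\Nb_r(x)$, and Euclidean balls by $\Bb_r(z)$. We fix $r_0>0$ so small that balls of radius at most $r_0$ are nearly Euclidean. We refer to \cite{Mag,Sim} for standard facts on Caccioppoli sets and varifolds.

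\subsection{Prescribing functions}
Let $\cM$ be the set of Borel measures $\mu$ on $N$ with $\mu(\Nb_r(x))\leq r^n$ for all $x$ and $r$. For a Borel function $h$ put
$$\|h\|_*=\sup\Big\{r^{1-n}\int_{\Nb_r(x)}|h|\,d\mu:\ \mu\in\cM,\ x\in N,\ r>0\Big\}.$$
Let $\cT$ be the space of Borel functions that are $\|\cdot\|_*$-limits of continuous functions.

\begin{lem}\label{lem:trace}
Let $1<p<n+1$ and $s=\frac{np}{n+1-p}$. Then $\|h\|_{L^s(\mu)}\leq C\|h\|_{W^{1,p}}$ for all $h\in W^{1,p}(N)$ and $\mu\in\cM$. In particular $C^0(N)+W^{1,(n+1)/2}(N)\subset\cT$.
\end{lem}
\begin{proof}
The Meyers--Ziemer inequality \cite{MZ} states that $\int|f|\,d\mu\leq C\|f\|_{W^{1,1}}$ for $f\in C^1(N)$ and $\mu\in\cM$. For smooth $h$ apply it to $f=|h|^s$, and use the H\"older and Sobolev inequalities. A general $h$ is a limit of smooth functions in $W^{1,p}$ and $\Hn$-a.e., and $\mu\ll\Hn$. For $p=\frac{n+1}2$ we have $s=n$, and $\|h\|_*\leq\sup_{\mu\in\cM}\|h\|_{L^n(\mu)}$ by H\"older's inequality.
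\end{proof}

A \emph{pair of bounds} for a Borel function $g$ is a pair $g^\pm\in\cT$ with $g^-\leq g\leq g^+$ everywhere. \emph{Until the end of Section~\ref{proof} we assume only that $g$ has a pair of bounds.} A set is a \emph{solution} in $U$ if it has mean curvature $H$ in $U$ and, for every pair of bounds, $g^-\leq H\leq g^+$ a.e. If $g\in\cT$, this says that $H=g$.

Fix one pair of bounds and put $\bar g=|g^-|+|g^+|+1\in\cT$. As $r\to0$, uniformly in $x\in N$ and $\mu\in\cM$,
\begin{equation}\label{eq:small}
\int_{\Nb_r(x)}\bar g\,d\mu=o(r^{n-1}),\qquad \int_{\Nb_r(x)}\bar g=o(r^n).
\end{equation}
The first relation is clear for bounded functions and passes to $\|\cdot\|_*$-limits. The second follows because $(Cr)^{-1}\mathcal H^{n+1}\res\Nb_r(x)\in\cM$. Hence there is $\kappa$ such that, for all $G$ and $r\leq r_0$,
\begin{equation}\label{eq:ball}
\max\{F(G\cup\Nb_r(x)),\,F(G\setminus\Nb_r(x))\}\leq F(G)-\mu_G(\Nb_r(x))+\kappa r^n.
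\end{equation}
Replacing $g$ by $-g$ and every set by its complement changes $F$ by a constant and preserves solutions. The words ``by symmetry'' refer to this operation.

\subsection{First variation}
Given a pair of bounds and a smooth vector field $X$, put
$$\Psi(G,X)=\int\Big(\dv_{\p^\star G}X+\max\{g^-X\cdot\nu_G,\ g^+X\cdot\nu_G\}\Big)d\mu_G.$$

\begin{lem}\label{lem:variation}
Suppose that the perimeter measures of $G$ and $G_j$, restricted to $U$, lie in a fixed multiple of $\cM$. Let $X\in C_c^\infty(U;TN)$ have flow $\phi_t$.
\begin{itemize}
\item[{\rm(i)}] $G$ has mean curvature $H\in[g^-,g^+]$ in $U$ if and only if $\Psi(G,X)\geq0$ for all such $X$.
\item[{\rm(ii)}] If $G_j\to G$ and $\mu_{G_j}\to\mu_G$ in $U$, then $\Psi(G_j,X)\to\Psi(G,X)$.
\item[{\rm(iii)}] $F(\phi_tG)-F(G)\leq\int_0^t\Psi(\phi_\tau G,X)\,d\tau$ for $t\geq0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) If $\Psi\geq0$, the first variation of $\p^\star G$ is bounded by $\int(|g^-|+|g^+|)|X|\,d\mu_G$. So there is a mean curvature vector $\vec H\in L^1$. By approximation and localisation, at a.e.\ point $\vec H\cdot v\leq\max\{g^-\nu_G\cdot v,\,g^+\nu_G\cdot v\}$ for all vectors $v$. This means that $\vec H$ lies on the segment from $g^-\nu_G$ to $g^+\nu_G$. The converse is immediate.

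(ii) For continuous $g^\pm$ this is Reshetnyak's continuity theorem. Replacing $g^\pm$ by $\|\cdot\|_*$-close continuous functions changes $\Psi$ by a uniformly small amount.

(iii) For smooth $h$,
$$\int_{\phi_tG}h-\int_Gh=-\int_0^t\!\!\int h\,X\cdot\nu_{\phi_\tau G}\,d\mu_{\phi_\tau G}\,d\tau.$$
This is an identity between finite signed measures. It therefore holds for bounded Borel $h$, and for $h=g$ by dominated convergence. Now add the first variation of perimeter.
\end{proof}

\subsection{Blow-ups}\label{sub:blowups}
We use the following compactness theorem. Suppose that $G_j\to E$ and that the varifolds $|\p^\star G_j|$ have locally bounded mass and first variation, uniformly in $j$. Then they subconverge to an integral varifold (Allard \cite{All}). Up to an $\Hn$-null set, its multiplicity is odd exactly on $\p^\star E$ (White \cite{Wh2}). We call the last statement \emph{parity}.

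Fix a large constant $K$, depending only on $N$ and $\bar g$. A set $G$ is \emph{controlled} in $U$ if $K^{-1}\mu_G\res U\in\cM$ and $G$ has mean curvature $H$ in $U$ with $|H|\leq\bar g$. A pair $(\mu,E)$ is controlled in $U$ if it is a limit in $U$ of pairs $(\mu_{G_j},G_j)$ with $G_j$ controlled in $U$. We identify $G$ with $(\mu_G,G)$.

Let $t_k\to0$ and $R_k\to\infty$, and let $(\mu_k,E_k)$ be controlled in $\Nb_{R_kt_k}(y_k)$. Rescale by $t_k^{-1}\exp_{y_k}^{-1}$, multiplying measures by $t_k^{-n}$. By \eqref{eq:small} and a diagonal argument, a subsequence of the rescaled measures converges to $\|V\|$, where $V$ is a stationary integral varifold in $\R^{n+1}$ with $\|V\|(\Bb_r(z))\leq Kr^n$. The complement of $\spt\|V\|$ is the disjoint union of two open \emph{phases} $\Omega^\pm$, where $\Omega^+$ is the limit of the rescaled $E_k$. Parity holds for $V$ and $\Omega^+$.

We call $V$, with its phases, a \emph{blow-up at} $(y_k,t_k)$. We pass to such subsequences without comment. If the pair and the centre $y\in\spt\mu$ are fixed, $V$ is a \emph{tangent} at $y$. Tangent cones of a blow-up, at a point or at infinity, are again blow-ups. The tangent cones at $0$ and at infinity of a tangent at $y$ are again tangents at $y$.

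\begin{lem}\label{lem:flat}
{\rm(i)} In a blow-up, the rescaled supports converge to $\spt\|V\|$ locally in Hausdorff distance.

{\rm(ii)} Let $(\mu_k,E_k)$ be controlled in $\Nb_{t_k}(y_k)$, with $t_k\to0$. Suppose that near the origin the rescaled measures converge to $\Hn\res P$, for a hyperplane $P\ni0$. Then every non-zero blow-up at $(y_k,t_k')$ with $t_k'/t_k\to0$ is a hyperplane of multiplicity one. For large $k$, there is a neighbourhood of $y_k$ in which $\mu_k=\mu_{E_k}$ and $E_k$ is flat.
\end{lem}
\begin{proof}
Write $\theta_k(z,r)=\mu_k(\Nb_r(z))/(\omega_nr^n)$.

(i) Suppose that points $z_k\in\spt\mu_k$ converge, after rescaling, to a point outside $\spt\|V\|$. We may assume that $\mu_k$ has density at least one at $z_k$. The infimum $s_k$ of the radii $r$ with $\theta_k(z_k,r)<\frac12$ is then positive and $O(t_k)$. Choose such a radius $r_k\leq2s_k$. The blow-up at $(z_k,r_k)$ has $0$ in its support and mass at most $\omega_n/2$ in $\Bb_1$. This contradicts the monotonicity formula. The other inclusion follows from convergence of measures.

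(ii) By Allard's regularity theorem there is $\epsilon\in(0,1)$ such that a non-zero stationary integral varifold in $\R^{n+1}$ with density at infinity at most $1+\epsilon$ is a hyperplane of multiplicity one. Choose $r_k$ with $t'_k\ll r_k\ll t_k$ so that the blow-up at $(y_k,r_k)$ is $|P|$. We claim that, for large $k$,
$$\theta_k(z,r)\leq1+\epsilon\qquad\text{for all }z\in\Nb_{r_k}(y_k),\ r\leq r_k.$$
If not, choose $(z_k,s_k)$ violating this, with $s_k$ at least half the supremum of the violating radii. Then $s_k/r_k\to0$. The blow-up at $(z_k,s_k)$ has density at infinity at most $1+\epsilon$ and mass at least $(1+\epsilon)\omega_n$ in $\overline{\Bb}_1$, which is impossible.

The claim shows that every non-zero blow-up at $(y_k,t_k')$ is a hyperplane of multiplicity one. For fixed large $k$, the same holds for blow-ups of $\mu_k$ with centres in $\Nb_{r_k}(y_k)$, and $\mu_k$ has multiplicity one in that ball. Parity and (i) give the remaining assertions.
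\end{proof}

A point of $\spt\mu$ is \emph{simple} if \emph{some} tangent there is a hyperplane of multiplicity one. By the lemma, this holds exactly when $\mu=\mu_E$ and $E$ is flat near the point. A point is \emph{double} if \emph{every} tangent there is a double plane, that is, a hyperplane of multiplicity two.

\subsection{Stable minimal varifolds}\label{sub:stable}
A \emph{classical cone} is a stationary cone supported on three or more distinct half-hyperplanes with a common boundary, its \emph{axis}. The smooth embedded part of $\spt\|V\|$ is denoted by $\reg V$, and the rest by $\sing V$. We call $V$ \emph{stable} in $U$ if
$$Q(\varphi):=\int_{\reg V}\big(|\nabla\varphi|^2-|\mathrm{II}|^2\varphi^2\big)\,d\Hn\geq0\qquad\text{for all }\varphi\in C^1_c(\reg V\cap U).$$

\begin{thm}[Wickramasekera {\cite[Theorems 3.1 and 3.3]{Wic}}]\label{thm:wic}
Consider stationary integral $n$-varifolds in an open set $U\subset\R^{n+1}$ that are stable in $U$ and have no classical cone as a tangent cone.
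\begin{itemize}
\item[{\rm(i)}] The singular set of such a varifold is empty if $n\leq6$, is discrete if $n=7$, and has dimension at most $n-7$ if $n\geq8$.
\item[{\rm(ii)}] Suppose that such varifolds $V_i$ converge to $V$. Near any point of $\reg V$ of multiplicity $q$, and for large $i$, $V_i$ is a sum of $q$ ordered minimal graphs converging smoothly to $\reg V$.
\end{itemize}
\end{thm}
The structural hypothesis of \cite{Wic} follows from the assumption on tangent cones by Hopf's boundary point lemma. Let $\cS$ be the class of these varifolds when $U=\R^{n+1}$.

Write $\mu_{y,t}$ for the rescaling of $\mu$ at $(y,t)$, and put
$$\Delta_\mu(y,t)=\min_P\ \sup_f\Big|\int f\,d\mu_{y,t}-2\int_Pf\,d\Hn\Big|.$$
Here $P$ ranges over hyperplanes through $0$, and $f$ over $1$-Lipschitz functions vanishing outside $\Bb_1$. This quantity is continuous in $(\mu,y,t)$.

\begin{lem}\label{lem:bernstein}
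There is $\delta_0>0$ with the following properties.
\begin{itemize}
\item[{\rm(i)}] If $V\in\cS$ and $\Delta_{\|V\|}(0,R)\leq\delta_0$ for all large $R$, then $V$ is the sum of two parallel hyperplanes, possibly equal.
\item[{\rm(ii)}] Let $(\mu,E)$ be controlled near $y$. If every conical tangent at $y$ is a double plane, then $y$ is double. This is the case if all conical tangents at $y$ lie in $\cS$ and $\Delta_\mu(y,t)\leq\delta_0$ for all small $t$.
\end{itemize}
\end{lem}
\begin{proof}
(i) By Theorem~\ref{thm:wic}(ii), if $\delta_0$ is small then in $\Bb_{R/2}$ the varifold $V$ is a sum of two ordered minimal graphs with $|\mathrm{II}|\leq1/R$. Let $R\to\infty$.

(ii) Any tangent at $y$ has density two both at $0$ and at infinity. By monotonicity it is a cone, hence a double plane. The last assertion follows from (i).
\end{proof}

\section{Regularity of limits of one-sided minimisers}\label{regularity}
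\subsection{Main theorem}
A point of $\spt\mu$ is \emph{regular} for $(\mu,E)$ if it is quasi-embedded and the sets $E_i$ in Definition~\ref{def:qe} are solutions.

\begin{Dfi}[{\sc admissible sets and approximable pairs}]\label{def:adm}
Let $U$ be a ball of radius at most $r_0$, and let $0\leq\delta\leq1$. A set $G$ is \emph{$\delta$-admissible} in $U$ if there are $\epsilon>0$ and a Borel function $\tilde g$ with $|\tilde g-g|\leq\delta$ such that the corresponding energy satisfies
$$\tilde F(G)\leq\tilde F(Y)\quad\text{whenever }Y\triangle G\subset U\text{ and either }Y\subset G\text{ or }|Y\triangle G|<\epsilon.$$
A pair $(\mu,E)$ is \emph{approximable} in $U$ if it is a limit in $U$ of $\delta_j$-admissible sets with $\delta_j\to0$. No lower bound on $\epsilon$ is required along the sequence.
\end{Dfi}

An admissible set is controlled in $U$. Indeed, comparison with $G\setminus(\Nb_r(x)\cap U)$ gives $\mu_G(\Nb_r(x)\cap U)\leq Kr^n$. Lemma~\ref{lem:variation}, applied to $\tilde g$, then gives
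\begin{equation}\label{eq:approx}
g^--\delta\leq H\leq g^++\delta\quad\text{for every pair of bounds.}
\end{equation}

\begin{thm}\label{thm:regularity}
Let $x_k\in\spt\mu$, $r_k\to0$ and $R_k\to\infty$. Suppose that $(\mu,E)$ is approximable in $\Nb_{R_kr_k}(x_k)$ and has blow-up $V$ at $(x_k,r_k)$.
\begin{itemize}
\item[{\rm(i)}] $V\in\cS$, and its multiplicity on $\reg V$ is at most two.
\item[{\rm(ii)}] If $V$ is supported on a hyperplane, then $x_k$ is regular for large $k$.
\end{itemize}
\end{thm}
The proof is completed in Section~\ref{sub:regproof}.

\subsection{Reducible blow-ups}\label{sub:reducible}
For a blow-up $V$ and a bounded open Lipschitz set $D\subset\R^{n+1}$, put
$$e^\pm(D)=\Hn(\p D\setminus\Omega^\pm)-\|V\|(D),\qquad e(D)=\max\{e^+(D),e^-(D)\}.$$
Suppose that $V$ is a blow-up of sets $G_k$ at $(y_k,t_k)$, and let $D^k=\exp_{y_k}(t_kD)$. By Lemma~\ref{lem:flat}(i), a compact subset of $\Omega^+$ eventually lies in the interior of the rescaled $G_k$, and a compact subset of $\Omega^-$ in the exterior. Together with \eqref{eq:small} this gives
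\begin{equation}\label{eq:e}
\begin{aligned}
\limsup_k\ t_k^{-n}\big(F(G_k\cup D^k)-F(G_k)\big)&\leq e^+(D),\\
\limsup_k\ t_k^{-n}\big(F(G_k\setminus D^k)-F(G_k)\big)&\leq e^-(D).
\end{aligned}
\end{equation}
The same holds for the energies $\tilde F$ of Definition~\ref{def:adm}.

We call $V$ \emph{inward minimising} if $e^-(D)\geq0$ for all $D$. This property passes to tangent cones, again by convergence of supports. By \eqref{eq:e}, it holds for blow-ups of sets that are admissible in balls $\Nb_{R_kt_k}(y_k)$ with $R_k\to\infty$.

We call $V$ \emph{reducible} in a bounded open set $U$ if there is $\gamma>0$ with the following property. For every $\delta>0$ there are open Lipschitz sets $\emptyset=D_0,D_1,\dots,D_m\subset\subset U$ with
$$|D_{a}\triangle D_{a-1}|<\delta\ \text{ and }\ e(D_a)<\delta\quad(1\leq a\leq m),\qquad e(D_m)\leq-\gamma.$$

\begin{lem}\label{lem:reducible}
A blow-up $V$ is reducible in $U$ in each of the following cases:
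\begin{itemize}
\item[{\rm(a)}] $V$ is not stable in $U$;
\item[{\rm(b)}] $U$ contains a point of $\reg V$ of multiplicity at least three;
\item[{\rm(c)}] $V$ is a classical cone whose axis meets $U$.
\end{itemize}
Hence an inward minimising blow-up lies in $\cS$ and has multiplicity at most two on its regular part.
\end{lem}
\begin{proof}
Consider a component of $\reg V$ of multiplicity $q$. Let $k^\pm\in\{0,1,2\}$ be the number of its local sides lying in $\Omega^\pm$. These numbers are constant on the component, and $k^\pm\leq q$ by parity. Put $k=\max\{k^+,k^-\}\geq1$.

Let $O$ be a smooth domain compactly contained in this component and in $U$, and let $0\leq\varphi\in C_c^\infty(O)$. For small $\tau>0$ and $t\geq0$ put
$$D_{\tau,t}=\{x+v:\ x\in O,\ v\perp T_xO,\ |v|<\tau+t\varphi(x)\}.$$
The lateral boundary has area $O(\tau)$, and the second variation formula applies to each of the two faces. Thus
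$$e(D_{\tau,t})\leq(k-q)\Hn(O)+\tfrac k2t^2Q(\varphi)+C(t^3+\tau).$$
In case (b) use the chain $\emptyset,D_{\tau,0}$. In case (a) we can choose the component, $O$ and $\varphi\geq0$ so that $Q(\varphi)<0$. Fix a small $t_1>0$. Use $\emptyset$ followed by the sets $D_{\tau,t}$, with $t$ in a fine partition of $[0,t_1]$ and $\tau$ small depending on $\delta$.

In case (c), the cross-section of $V$ consists of rays with multiplicities $q_i$. Let $\Pi$ be the open convex polygon spanned by their unit vectors. It contains $0$ by stationarity, and the mass of the cross-section in $\Pi$ is $\sum q_i$. Each side of $\Pi$ has length less than $2$, and the number of sides in $\Omega^\pm$ is $\frac12\sum k_i^\pm\leq\frac12\sum q_i$. So for $D=\Pi\times\Bb^{n-1}_L$ we have $e(D)\leq-cL^{n-1}+CL^{n-2}$, which is negative for large $L$. Since $e(z+tD)=t^ne(D)$ for $z$ on the axis, the sets $z+tD$ with $0\leq t\leq t_1$ provide the chains.

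Finally, neither an inward minimising blow-up nor any of its tangent cones is reducible.
\end{proof}

\subsection{Regularity, Part I: separation of two sheets}
\begin{lem}\label{lem:split}
Let $G_k$ be controlled sets whose blow-up at $(x_k,r_k)$ is $2|P|$, with $0\in P$. Suppose that:
\begin{itemize}
\item[{\rm(a)}] every blow-up at $(y_k,t_k)$, with $y_k\in\Nb_{5r_k}(x_k)$ and $t_k\leq r_k$, is inward minimising;
\item[{\rm(b)}] at most one point $y\in\p G_k\cap\Nb_{r_k}(x_k)$ satisfies $\Delta_{\mu_{G_k}}(y,t)<\delta_0$ for all $t\leq r_k$.
\end{itemize}
Then for large $k$, in $\Nb_{r_k}(x_k)$, the set $G_k$ is a disjoint union of sets $G_k^1$, $G_k^2$ with $\mu_{G_k}=\mu_{G_k^1}+\mu_{G_k^2}$. Each has the same mean curvature as $G_k$. After rescaling, they converge to the two components of $\Bb_1\setminus P$.
\end{lem}
\begin{proof}
Rescale so that $r_k=1$, and use normal coordinates with $P=\{x^{n+1}=0\}$. The set $\p G_k$ has zero volume, since by Lemma~\ref{lem:flat}(i) it has no Lebesgue density point. We may therefore take $G_k$ to be a union of components of the complement of $\p G_k$.

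\emph{Step 1: every blow-up at $(y_k,t_k)$, with $y_k\in\p G_k\cap\Bb_5$ and $t_k\leq1$, is a sum of one or two parallel hyperplanes.} Put
$$\rho_k(y)=\sup\{t\leq1:\ \Delta_{\mu_{G_k}}(y,t)\geq\delta_0\},\qquad\sup\emptyset=0.$$
Since the measures and their supports converge, $\rho_k\to0$ uniformly on $\p G_k\cap\Bb_5$. If $t_k$ stays away from zero, the blow-up is a double plane. If $t_k\to0$ and $\rho_k(y_k)/t_k$ is bounded, the assertion follows from (a) and Lemmas~\ref{lem:reducible} and \ref{lem:bernstein}(i).

Take in particular $t_k=\rho_k(y_k)>0$. The limit has $\Delta(0,1)=\delta_0$, so its two hyperplanes are distinct, and one of them contains $0$. Lemma~\ref{lem:flat}(ii) now settles the remaining case $t_k/\rho_k(y_k)\to0$. It also shows that, for large $k$, every $y$ with $\rho_k(y)>0$ is simple.

When there are two distinct hyperplanes, the slab between them lies in $\Omega^-$. Otherwise both outer half-spaces would lie in $\Omega^-$, by parity, and a wide cylinder $D$ crossing the slab would have $e^-(D)<0$. For the same reason, a double plane has $\Omega^-=\emptyset$.

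\emph{Step 2: construction of the two sets.} Let $d=\dist(\cdot,\p G_k)$. For large $k$, and $z\in G_k\cap\Bb_4$ with $d(z)<1$, any two shortest geodesics from $z$ to $\p G_k$ make an angle at most $\pi/6$ at $z$. If this failed at points $z_k$, we would blow up at a nearest boundary point with scale $d(z_k)$. The limit of the $z_k$ would be a point of $\Omega^+$ with two nearest points on the hyperplanes, which Step 1 excludes.

As in \cite{GS}, a partition of unity now gives a smooth vector field of length at most $1$ on $G_k\cap\Bb_4\cap\{d<1\}$, along whose trajectories $d$ increases at rate at least $\frac12$. A trajectory starting in $G_k\cap\Bb_2$ reaches $\{d>\frac12\}$ inside $\Bb_4$. From then on it remains in one of the sets $\{\pm x^{n+1}>\frac14\}$. Assign the starting point to $G_k^1$ or $G_k^2$ according to this sign. Points with $d\geq1$ are assigned by their own sign.

This is a partition of $G_k\cap\Bb_2$ into two open sets. For fixed $\epsilon>0$ and large $k$, the connected sets $\Bb_2\cap\{\pm x^{n+1}>\epsilon\}$ lie in $G_k$. So the $G^i_k$ converge to the two half-balls.

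\emph{Step 3: the boundaries separate.} Fix a large $k$ and a simple point $y\in\p G_k\cap\Bb_1$. For small $t$, $G_k$ is close to a half-space in $\Nb_{5t}(y)$. Hence $G_k\cap\Nb_{3t}(y)\cap\{d\geq t\}$ lies in a connected subset of $G_k\cap\Bb_2$. Every trajectory starting in $G_k\cap\Nb_t(y)$ meets this set. So near $y$ one of the $G^i_k$ coincides with $G_k$ and the other is empty.

By (b) and Step 1, this proves the assertions on perimeter and mean curvature away from at most one point. A point is removable for the perimeter. It is also removable for the first variation: a cut-off at scale $t$ produces an error $O(t^{n-1})$, and $n\geq2$.
\end{proof}

\subsection{Regularity, Part II: proof of Theorem~\ref{thm:regularity}}\label{sub:regproof}
\begin{proof}
For each $k$, let $G_{k,j}$ be admissible sets converging to $(\mu,E)$ in $\Nb_{R_kr_k}(x_k)$. There are indices $J_k$ such that, for every choice of $j_k\geq J_k$, the blow-up of $G_{k,j_k}$ at $(x_k,r_k)$ is $V$. So $V$ is inward minimising, and (i) follows from Lemma~\ref{lem:reducible}.

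If $V=|P|$, then by Lemma~\ref{lem:flat}(ii) we have $\mu=\mu_E$ near $x_k$, and $E$ is flat there. By \eqref{eq:approx} and Lemma~\ref{lem:variation}, $E$ is a solution there.

Let $V=2|P|$. An admissible set has no double point. Indeed, a double plane has one empty phase by parity, so $e^+(\Bb_1)<0$ or $e^-(\Bb_1)<0$. By \eqref{eq:e}, this contradicts minimality under modifications of small volume. In view of Lemma~\ref{lem:bernstein}(ii), every sequence $G_{k,j_k}$ as above therefore satisfies the hypotheses of Lemma~\ref{lem:split}.

Consequently, for large $k$, all $G_{k,j}$ with $j\geq J_k$ split into two sets $G^i_{k,j}$. Let $j\to\infty$ along a subsequence. We obtain pairs $(\mu_k^i,E_k^i)$, controlled in $\Nb_{r_k}(x_k)$, with
$$\mu=\mu^1_k+\mu^2_k,\qquad\chi_E=\chi_{E^1_k}+\chi_{E^2_k}.$$
As $k\to\infty$, the rescaled $E^i_k$ converge to half-balls. By lower semicontinuity, any limit of the rescaled $\mu^i_k$ is at least $\Hn\res P$ in $\Bb_1$. The two limits add up to $2\Hn\res P$, so both equal $\Hn\res P$. Lemma~\ref{lem:flat}(ii) shows that near $x_k$ we have $\mu_k^i=\mu_{E_k^i}$ with $E_k^i$ flat. Each $E^i_k$ is a solution there, by \eqref{eq:approx} and Lemma~\ref{lem:variation}.
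\end{proof}

\subsection{A criterion for approximability}
\begin{lem}\label{lem:replace}
Let $A^j\to E$ and $\mu_{A^j}\to\mu$ in $N$, and let $U$ be a ball of radius at most $r_0$. Suppose that:
\begin{itemize}
\item[{\rm(a)}] there are $\epsilon_j>0$ such that $F(Y)\geq F(A^j)$ whenever $Y\supset A^j$ and $|Y\setminus A^j|<\epsilon_j$;
\item[{\rm(b)}] $\eta_j:=F(A^j)-\inf\{F(Y):\ A^j\setminus U\subset Y\subset A^j\}\to0$.
\end{itemize}
Then $(\mu,E)$ is approximable in $U$.
\end{lem}
\begin{proof}
Put $\delta_j=\sqrt{\eta_j}+1/j$ and $\tilde g=g+\delta_j\chi_{A^j}$, so that $\tilde F(Y)=F(Y)-\delta_j|Y\cap A^j|$. Let $G_j$ minimise $\tilde F$ among the sets in (b). Comparison with $A^j$ gives $F(G_j)\leq F(A^j)$ and $|A^j\setminus G_j|\leq\eta_j/\delta_j\to0$.

Suppose that $Y\triangle G_j\subset U$ and $|Y\triangle G_j|<\epsilon_j$. Then $F(Y\cup A^j)\geq F(A^j)$ by (a), so $F(Y\cap A^j)\leq F(Y)$ by \eqref{eq:submod}. Hence $\tilde F(G_j)\leq\tilde F(Y\cap A^j)\leq\tilde F(Y)$. Competitors $Y\subset G_j$ are covered by the definition of $G_j$. Thus $G_j$ is $\delta_j$-admissible.

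It remains to show that $\mu_{G_j}\to\mu$. Given a smooth $f:N\to[0,1]$, use in (b) the set equal to $G_j$ on $\{f>t\}$ and to $A^j$ elsewhere. Integrating over $t\in(0,1)$ with the coarea formula gives
$$\int f\,d\mu_{G_j}\geq\int f\,d\mu_{A^j}-\eta_j-\int_{A^j\setminus G_j}(|\nabla f|+|g|).$$
So every subsequential limit of $\mu_{G_j}$ is at least $\mu$. Its mass is at most $\mu(N)$, because $F(G_j)\leq F(A^j)$. Hence it equals $\mu$.
\end{proof}

\section{A min-max construction on Caccioppoli sets}\label{minmax}
Let $X_\ell=\{G:F(G)\leq\ell\}$, which is a compact metric space. Put $W_0=\max\{F(\emptyset),F(N)\}$ and
$$W=\inf\{\ell:\ \emptyset\text{ and }N\text{ lie in the same connected component of }X_\ell\}.$$

\begin{lem}\label{lem:wall}
$W_0<W\leq C(N)+\int_{\{g<0\}}|g|$.
\end{lem}
\begin{proof}
Cover $N$ by finitely many small balls and grow them one after another. This is a path from $\emptyset$ to $N$ with perimeter at most $C(N)$, which proves the upper bound.

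Let $|G|=v$ be small. Each Lebesgue density point of $G$ is the centre of a ball, of radius $r\leq Cv^{1/(n+1)}$, exactly half of which lies in $G$. The relative isoperimetric inequality gives $r^n\leq C\mu_G(\Nb_r)$ for this ball. By Vitali's covering lemma and \eqref{eq:small}, $\int_G|g|\leq\frac12P(G)$ if $v$ is small enough. Then $F(G)\geq cv^{n/(n+1)}$. A connected family containing $\emptyset$ and $N$ contains a set of volume $v$, so $W>F(\emptyset)$. By symmetry $W>F(N)$.
\end{proof}

Local minimisers are understood with respect to the distance $|G\triangle G'|$. \emph{In the rest of this section we assume that}
\begin{equation}\label{eq:H}
F\text{ has no local minimiser in }X_W\text{ other than }\emptyset\text{ and }N.
\end{equation}
Let $W_0<\ell<W$. Since $X_\ell$ is compact, it is a disjoint union of two compact sets $\cA_\ell\ni\emptyset$ and $\cB_\ell\ni N$. A minimiser of $F$ on a non-empty, relatively open and closed subset of $X_\ell$ is a local minimiser. So by \eqref{eq:H} every such subset contains $\emptyset$ or $N$. Hence $\cA_\ell$ and $\cB_\ell$ are connected, and they increase with $\ell$. Put
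$$\cA=\bigcup_{\ell<W}\cA_\ell,\qquad\cB=\bigcup_{\ell<W}\cB_\ell,\qquad d(\ell)=\dist(\cA_\ell,\cB_\ell)>0.$$
Every set with $F<W$ lies in exactly one of the two \emph{classes} $\cA$ and $\cB$. The class is constant along continuous paths in $X_\ell$, and it is preserved under limits in $X_\ell$.

\begin{lem}\label{lem:order}
{\rm(i)} No member of $\cA$ contains a member of $\cB$.

{\rm(ii)} If $G$ and $G'$ agree outside $\Nb_r(x)$, where $r\leq r_0$, and $\max\{F(G),F(G')\}+\kappa r^n<W$, then they lie in the same class.
\end{lem}
\begin{proof}
(i) Suppose that for some $\ell$ there are pairs $(A,B)\in\cA_\ell\times\cB_\ell$ with $B\subset A$. Choose one that minimises $F(A)+F(B)$. Then $F(A')\geq F(A)$ for $A'\supset A$ with $|A'\setminus A|<d(\ell)$. Likewise $F(B')\geq F(B)$ for $B'\subset B$ with $|B\setminus B'|<d(\ell)$.

Let $G$ minimise $F$ among sets with $B\subset G\subset A$. If $|Y\triangle G|<d(\ell)$, two applications of \eqref{eq:submod} give
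$$F(Y)\geq F(Y\cap A)\geq F((Y\cap A)\cup B)\geq F(G).$$
So $G$ is a local minimiser in $X_\ell$. Since $B\neq\emptyset$ and $A\neq N$, this contradicts \eqref{eq:H}.

(ii) By \eqref{eq:ball}, the paths $G\cup\Nb_t(x)$ and $G'\cup\Nb_t(x)$, $0\leq t\leq r$, lie in some $X_\ell$ with $\ell<W$. They end at the same set.
\end{proof}

A \emph{closest pair} at level $\ell$ is a pair $(A,B)\in\cA_\ell\times\cB_\ell$ with $|A\triangle B|=d(\ell)$.

\begin{lem}\label{lem:pair}
A closest pair has the following properties.
\begin{itemize}
\item[{\rm(i)}] $A\subset B$ and $F(A)=F(B)=\ell$.
\item[{\rm(ii)}] $F(Y)\geq\ell$ whenever $A\subset Y\subset B$.
\item[{\rm(iii)}] If $Y\supset A$ and $F(Y)<\ell$, then $Y\in\cB$, and hence $|Y\setminus A|\geq d(\ell)$.
\item[{\rm(iv)}] $\mu_A(\Nb_r(x))$ and $\mu_B(\Nb_r(x))$ are at most $2\kappa r^n$ for all $x$ and $r\leq r_0$.
\end{itemize}
\end{lem}
\begin{proof}
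(i) By \eqref{eq:submod} and Lemma~\ref{lem:order}(i), either $A\cap B\in\cA_\ell$ or $A\cup B\in\cB_\ell$. In both cases $d(\ell)\leq|B\setminus A|$, so $A\subset B$. If $F(A)<\ell$, add to $A$ a small ball centred at a density point of $B\setminus A$. The result lies in $\cA_\ell$ and is closer to $B$, which is impossible. By symmetry $F(B)=\ell$.

(ii) By the definition of $d(\ell)$, the only members of $X_\ell$ between $A$ and $B$ are $A$ and $B$.

(iii) By (ii), $F(Y\cap B)\geq\ell=F(B)$. So $F(Y\cup B)\leq F(Y)<\ell$, and $Y\cup B\in\cB_\ell$ by Lemma~\ref{lem:order}(i). The distance from $Y$ to $Y\cup B$ is $|B\setminus Y|\leq d(\ell)$. If $Y\in\cA$, these two sets would form a closest pair violating (i).

(iv) Suppose that $\mu_A(\Nb_r(x))>2\kappa r^n$. By \eqref{eq:ball}, the sets $A\setminus\Nb_r(x)$ and $A\cup\Nb_r(x)$ have energy less than $\ell-\kappa r^n$. The first lies in $\cA$ by Lemma~\ref{lem:order}(i), and the second lies in $\cB$ by (iii). This contradicts Lemma~\ref{lem:order}(ii). The bound for $B$ follows by symmetry.
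\end{proof}

\begin{Prop}\label{prop:gap}
As $\ell\uparrow W$ we have $d(\ell)\to0$ and $W-\ell\leq C\,d(\ell)^{n/(n+1)}$.
\end{Prop}
\begin{proof}
The function $d$ is non-increasing. Suppose that $d\geq d_0>0$, so that $\dist(\cA,\cB)\geq d_0$. For each $\ell>W$, the component of $X_\ell$ containing $\emptyset$ and $N$ contains a set at distance $d_0/2$ from $\cA$. A limit of such sets as $\ell\downarrow W$ lies in $X_W$ and has positive distance from $\cA\cup\cB=\{F<W\}$. It is therefore a local minimiser, contrary to \eqref{eq:H}.

The inequality follows from a cutting argument of width--volume type (compare \cite{Gu}). Let $(A,B)$ be a closest pair, $Z=B\setminus A$ and $\rho=d(\ell)^{1/(n+1)}$. Let $x_1,\dots,x_m$ be a maximal $\rho$-separated subset of $N$. By the coarea formula and bounded overlap there are radii $\rho_i\in(\rho,2\rho)$, with spheres null for $\mu_A+\mu_B$, such that
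$$\sum_i\Hn(Z\cap\p\Nb_{\rho_i}(x_i))\leq C|Z|/\rho=C\rho^n.$$
Let $U_a=\bigcup_{i\leq a}\Nb_{\rho_i}(x_i)$, $Y_a=A\cup(Z\cap U_a)$ and $Y'_a=A\cup(Z\setminus U_a)$. Then $F(Y_a)+F(Y'_a)\leq2\ell+C\rho^n$. Since $F(Y_a')\geq\ell$ by Lemma~\ref{lem:pair}(ii), we get $F(Y_a)\leq\ell+C\rho^n$.

Consecutive sets $Y_a$ agree outside a ball of radius $2\rho$, while $Y_0=A$ and $Y_m=B$ lie in different classes. By Lemma~\ref{lem:order}(ii), $\ell+C\rho^n+\kappa(2\rho)^n\geq W$.
\end{proof}

\section{Proof of the existence theorem}\label{proof}
By Lemma~\ref{lem:trace}, the first assertion of Theorem~\ref{thm:existence} is a special case of the following result. The hypersurface $M$ is the set of regular points, which is dense in $\spt\mu$ because $\mu(\Sigma)=0$.

\begin{thm}\label{thm:general}
Suppose that $g$ has a pair of bounds. Then there is a locally controlled pair $(\mu,E)$ with $0<\mu(N)\leq C(N)+\int_N|g|$ such that the set $\Sigma$ of non-regular points of $\spt\mu$ is empty if $n\leq6$ and has dimension at most $n-7$ if $n\geq7$.
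\end{thm}

\subsection{The three cases}
\emph{Case 1: \eqref{eq:H} fails.} Let $E\in X_W$ be a non-trivial local minimiser, and put $\mu=\mu_E$. Then $E$ is $0$-admissible in every sufficiently small ball.

If \eqref{eq:H} holds, take closest pairs $(A^j,B^j)$ at levels $\ell_j\uparrow W$. By Proposition~\ref{prop:gap}, along a subsequence both sets converge to the same $E$, and $F(E)\leq W$.

\emph{Case 2: $F(E)<W$.} By symmetry we may assume that $E\in\cB$. Let $\mu$ be a subsequential limit of $\mu_{A^j}$. We claim that $(\mu,E)$ is approximable in every ball $U$ of radius $r\leq r_0$ with $F(E)+2\kappa r^n<W$.

Hypothesis (a) of Lemma~\ref{lem:replace} is Lemma~\ref{lem:pair}(iii). If (b) failed, then along a subsequence there would be sets $Y_j$ in a fixed $X_\ell$, $\ell<W$, with $A^j\setminus U\subset Y_j\subset A^j$. They lie in $\cA_\ell$ by Lemma~\ref{lem:order}(i), so a limit of them is a member of $\cA$ containing $E\setminus U$. But $E\setminus U\in\cB$ by \eqref{eq:ball} and Lemma~\ref{lem:order}(ii). This contradicts Lemma~\ref{lem:order}(i) and proves the claim.

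\emph{Case 3: $F(E)=W$.} Here $P(A^j)$ and $P(B^j)$ converge to $P(E)$. So $\mu_{A^j}$ and $\mu_{B^j}$ both converge to $\mu:=\mu_E$.

In Cases 1 and 3 the set $E$ is non-trivial, and in Case 2 we have $\mu(N)>P(E)$. So $\mu\neq0$ in all cases. Moreover $\mu(N)\leq W+\int_Eg$, and Lemma~\ref{lem:wall} gives the area bound. We shall establish two further properties.
\begin{itemize}
\item[(P1)] Every blow-up of $(\mu,E)$ has multiplicity at most two on its regular part, has no classical tangent cone, and is stable near every point with at most one exception. Conical blow-ups lie in $\cS$.
\item[(P2)] Simple points and double points are regular.
\end{itemize}
In Cases 1 and 2 both follow from Theorem~\ref{thm:regularity}. That theorem also shows that in these cases every point with a planar tangent is regular.

\subsection{The case without loss of perimeter}
Throughout this subsection we are in Case 3.

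\begin{lem}\label{lem:E}
The set $E$ is a controlled solution in $N$. If $F(Y)<W$, then $Y\subset E$ implies $Y\in\cA$, and $Y\supset E$ implies $Y\in\cB$.
\end{lem}
\begin{proof}
The growth bounds for $A^j$, $B^j$ and $E$ follow from Lemma~\ref{lem:pair}(iv). Suppose that $\Psi(E,X)<0$ for some pair of bounds and some $X$. By Lemma~\ref{lem:variation}(ii), there are $t,\gamma>0$ such that $\Psi(\phi_\tau A^j,X)$ and $\Psi(\phi_\tau B^j,X)$ are at most $-\gamma$ for $\tau\in[0,t]$ and large $j$. By Lemma~\ref{lem:variation}(iii), the paths $\phi_\tau A^j$ and $\phi_\tau B^j$ stay in $X_{\ell_j}$, and they end in $\cA_{W-\gamma t}$ and $\cB_{W-\gamma t}$ respectively. Both endpoints converge to $\phi_tE$, which contradicts $d(W-\gamma t)>0$. So $E$ is a solution.

Let $Y\subset E$ with $F(Y)<W$. Since $Y\cup A^j\to E$, lower semicontinuity and \eqref{eq:submod} give
$$\limsup_jF(Y\cap A^j)\leq F(Y)+W-\liminf_jF(Y\cup A^j)\leq F(Y).$$
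So for large $j$ the sets $Y\cap A^j$ lie in a fixed $\cA_\ell$, and they converge to $Y$. The last assertion follows by symmetry.
\end{proof}

\begin{lem}\label{lem:two}
Suppose that blow-ups of $E$ at $(y_k,t_k)$ and $(y'_k,t_k)$ are reducible in $U$ and $U'$ respectively. Then $\exp_{y_k}(t_kU)$ and $\exp_{y'_k}(t_kU')$ intersect for all large $k$.
\end{lem}
\begin{proof}
Suppose that they are disjoint along a subsequence. Take chains $D_a$, $D'_b$ as in the definition of reducibility, with a common $\gamma$, a common length $m$ and $\delta<\gamma/4$. Put $E_{a,b}=(E\setminus D_a^k)\cup (D'_b)^k$. The two modifications have disjoint supports, so their effects on $F$ add. By \eqref{eq:e}, for large $k$ all the sets
$$E_{m,0},\ E_{m,1},\ \dots,\ E_{m,m},\ E_{m-1,m},\ \dots,\ E_{0,m}$$
have energy at most $\ell=W-\gamma t_k^n/2$. Consecutive sets are at distance at most $2\delta t_k^{n+1}$. By Proposition~\ref{prop:gap}, $d(\ell)\geq c\gamma^{(n+1)/n}t_k^{n+1}$. So if $\delta$ was chosen small enough, all these sets lie in one class. But $E_{m,0}\in\cA$ and $E_{0,m}\in\cB$ by Lemma~\ref{lem:E}.
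\end{proof}

In particular, no blow-up of $E$ is reducible in two disjoint sets. Now (P1) follows from Lemma~\ref{lem:reducible}. Indeed, the axis of a classical cone contains two distinct points because $n\geq2$, and an unstable cone is unstable in two disjoint annuli by scaling.

Call $x\in\spt\mu$ \emph{thin} if every tangent at $x$ is a cone of even multiplicity. Double points are thin. At a thin point, parity shows that the volume fraction of $E$ in $\Nb_t(x)$ can accumulate only at $0$ or $1$ as $t\to0$. Being continuous in $t$, it converges.

\begin{lem}\label{lem:thin}
Let $x$ be a thin point at which $E$ has Lebesgue density one. There is $c>0$ such that the following holds for all $y\neq x$, with $U=\Nb_{c\dist(x,y)}(y)$. If $E\setminus U\subset Y\subset E$, then $F(Y)\geq F(E)$. Moreover $(\mu,E)$ is approximable in $U$.
\end{lem}
\begin{proof}
Every tangent at $x$ is a cone with $\Omega^-=\emptyset$, so $e^+(\Bb_1)=-\|V\|(\Bb_1)\leq-\omega_n$. By \eqref{eq:e} there is $t_0>0$ with
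$$F(E\cup\Nb_t(x))\leq W-\tfrac12\omega_nt^n\qquad\text{for }t\leq t_0.$$
Put $t_1=\min\{t_0,\frac12\dist(x,y)\}$. Choose $c$, independently of $y$, so that $r=c\dist(x,y)$ satisfies $r<\min\{r_0,t_1\}$ and $\kappa r^n<\frac12\omega_nt_1^n$.

Suppose that $E\setminus U\subset Y\subset E$ and $F(Y)<W$. Then $Y\in\cA$ by Lemma~\ref{lem:E}. Along the path $Y\cup\Nb_t(x)$, $0\leq t\leq t_1$, the energy is at most $F(Y)-\frac12\omega_nt^n$. So $Y\cup\Nb_{t_1}(x)\in\cA$. On the other hand $E\cup\Nb_{t_1}(x)\in\cB$ by Lemma~\ref{lem:E}. These two sets agree outside $U$, contrary to Lemma~\ref{lem:order}(ii).

This proves the first assertion. By compactness and lower semicontinuity, it implies hypothesis (b) of Lemma~\ref{lem:replace} for the sets $A^j$. Hypothesis (a) is Lemma~\ref{lem:pair}(iii).
\end{proof}

\begin{proof}[Proof of {\rm(P2)} in Case 3]
Simple points are regular because $E$ is a solution. Let $x$ be double. If there is another double point, apply Lemma~\ref{lem:thin} at that point, using symmetry if necessary. Then $(\mu,E)$ is approximable near $x$, and Theorem~\ref{thm:regularity} shows that $x$ is regular.

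Suppose that $x$ is the only double point. By symmetry we may assume that $E$ has density one at $x$. We check the hypotheses of Lemma~\ref{lem:split} for $G_k=E$, $x_k=x$ and a sequence $r_k\to0$. Consider a blow-up at $(y_k,t_k)$. If $\dist(x,y_k)/t_k\to\infty$, it is inward minimising by Lemma~\ref{lem:thin} and \eqref{eq:e}. If this ratio is bounded, it is a double plane $2|P|$ with $\Omega^-=\emptyset$. This is inward minimising because $\Hn(\p D)\geq2\Hn(D\cap P)$. Hypothesis (b) holds by (P1) and Lemma~\ref{lem:bernstein}(ii).

So $E$ splits in $\Nb_{r_k}(x)$ into two controlled solutions. As in Section~\ref{sub:regproof}, each of their rescaled perimeter measures converges to a hyperplane of multiplicity one. By Lemma~\ref{lem:flat}(ii), both sets are flat near $x$ when $k$ is large.
\end{proof}

\subsection{The singular set}
We now finish the proof of Theorem~\ref{thm:general} in all three cases.

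Let $n\leq6$. By (P1) and Theorem~\ref{thm:wic}, every conical tangent is a hyperplane of multiplicity one or two. By Lemma~\ref{lem:bernstein}(ii), every point of $\spt\mu$ is simple or double. So $\Sigma=\emptyset$ by (P2).

Let $n\geq7$. Write $\Sigma=\Sigma'\cup\Sigma''$, where $\Sigma'$ consists of the points with no planar tangent and $\Sigma''$ is the rest.

\emph{The set $\Sigma'$.} Measure distances between measures by the test functions $f$ used to define $\Delta$. Let $\Sigma_m$ be the closed set of $y\in\spt\mu$ such that, for all $t\leq1/m$, the measure $\mu_{y,t}$ has distance at least $1/m$ from every hyperplane through $0$ of multiplicity one or two. Then $\Sigma'=\bigcup_m\Sigma_m$.

Suppose that $\mathcal H^\tau(\Sigma_m)>0$ for some $\tau>n-7$. Following Federer's argument (see \cite{Sim}), blow up at a point where $\Sigma_m$ has positive upper density for the content $\mathcal H^\tau_\infty$. Along suitable scales, the rescalings of $\Sigma_m$ converge to a set of positive $\mathcal H^\tau$ measure. By the definition of $\Sigma_m$ and by (P1), this set lies in the singular set of the tangent $V$. But $\dim_{\mathcal H}\sing V\leq n-7$ by (P1) and Theorem~\ref{thm:wic}(i). Hence $\dim_{\mathcal H}\Sigma'\leq n-7$.

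\emph{The set $\Sigma''$.} It is empty except possibly in Case 3. A point $y\in\Sigma''$ has a double plane as a tangent, but it is not double. By Lemma~\ref{lem:bernstein}(ii), $\Delta_\mu(y,\cdot)$ exceeds $\delta_0$ at arbitrarily small scales. Start from a scale at which $\Delta_\mu(y,\cdot)$ is very small, and decrease the scale until the value $\delta_0$ is reached. This shows that for every $L$ there are arbitrarily small $t$ with
\begin{equation}\label{eq:stop}
\Delta_\mu(y,t)=\delta_0,\qquad\Delta_\mu(y,\cdot)\leq\delta_0\ \text{ on }[t,Lt].
\end{equation}

Let $Z(i,L)$ be the set of $y\in\Sigma''$ satisfying \eqref{eq:stop} for some $t\in[2^{-i-1},2^{-i}]$. We claim that for some $L$ we have $\operatorname{diam}Z(i,L)\leq L2^{-i}$ for all $i\geq L$. Otherwise there are $i_k\geq k$ and points $y_k,y'_k\in Z(i_k,k)$ at distance greater than $k2^{-i_k}$. By Lemma~\ref{lem:two}, one of the two blow-ups at scale $2^{-i_k}$, say the one at $y_k$, is not reducible in any bounded set. It lies in $\cS$ by Lemma~\ref{lem:reducible} and (P1). By \eqref{eq:stop} and Lemma~\ref{lem:bernstein}(i), it consists of two distinct parallel hyperplanes. Then $y_k$ is simple by Lemma~\ref{lem:flat}(ii), a contradiction.

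For this $L$, every point of $\Sigma''$ lies in $Z(i,L)$ for infinitely many $i$. Since $\sum_i(L2^{-i})^\tau<\infty$ for all $\tau>0$, the set $\Sigma''$ has dimension zero. This proves Theorem~\ref{thm:general}.\qed

\subsection{Above the critical exponent}\label{sub:subcritical}
Suppose that $\sup_{\lambda\in\cM}\|\bar g\|_{L^s(\lambda)}<\infty$ for some $s>n$. By Lemma~\ref{lem:trace}, this holds with $g^\pm=g$ when $g\in C^0+W^{1,p}$ and $p>\frac{n+1}2$. Each sheet then has density one everywhere and mean curvature in $L^s$. By Allard's theorem \cite{All} it is locally a $C^{1,1-n/s}$ graph, and by elliptic regularity it is of class $W^{2,s}_{\rm loc}$. Remark~\ref{oss:immersion} provides the immersion.

It remains to show that $\Sigma$ is finite when $n=7$. The varifold with weight $\mu$ now has mean curvature in $L^s$, so all tangents are cones. By (P1), Theorem~\ref{thm:wic}(i) and Frankel's theorem \cite{Fr}, each has a smooth connected link and a constant multiplicity $q\in\{1,2\}$.

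The number $q$ is locally constant on the set of tangents at a point $x$. Indeed, by Theorem~\ref{thm:wic}(ii), the link of a nearby tangent is a sum of $q$ ordered graphs over the given two-sided link. These graphs coincide, because that link is connected and embedded. The set of tangents at $x$ is connected, so $q$ depends only on $x$.

Suppose that $y_k\in\Sigma\setminus\{x\}$ and $y_k\to x$. If $\epsilon_k\to0$ slowly enough, the blow-up at $(y_k,\epsilon_k\dist(x,y_k))$ is a hyperplane of multiplicity $q$. In Cases 1 and 2, Theorem~\ref{thm:regularity} shows that $y_k$ is regular. In Case 3, if $q=1$ then $y_k$ is simple. If $q=2$ then $x$ is thin, and $y_k$ is regular by Lemma~\ref{lem:thin} and Theorem~\ref{thm:regularity}, up to symmetry. Each alternative is a contradiction, so $\Sigma$ is finite. This completes the proof of Theorem~\ref{thm:existence}.\qed

For Remark~\ref{oss:bounded}, modify $g\in L^\infty(N)$ on a null set so that $g_*\leq g\leq g^*$ everywhere. By semicontinuity there are continuous functions $g_i^-\uparrow g_*$ and $g_i^+\downarrow g^*$. These are pairs of bounds, so every solution satisfies $g_*\leq H\leq g^*$ a.e.

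\section{Optimality of the exponent}\label{sharp}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{Step 1: reduction to compact families.} Let $\iota:S\to N$ be a connected component of the immersion associated with a compact $C^{1,\alpha}$ solution. Either some point of $\iota(S)$ has a single preimage, or every point has two. In the second case the two sheets coincide locally and have opposite normals. Then $\iota$ is minimal and $g\circ\iota=0$ a.e.

After reparametrisation $\iota=\iota_u$, where $\iota_u(x)=\Phi(x,u(x))$, $u\in C^{1,\alpha}(S)$, and $\Phi:S\times(-1,1)\to N$ is a smooth local diffeomorphism. By separability, countably many pairs $(S,\Phi)$ suffice for all immersions. Fix one, oriented so that $\nu$ points towards decreasing $u$. The equation takes the form
\begin{equation}\label{eq:graph}
-\dv a(x,u,Du)+b(x,u,Du)=J(x,u)\,g\circ\iota_u,
\end{equation}
where $a$, $b$ and $J>0$ are smooth and the left side is the Euler--Lagrange operator of area.

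Let $\mathcal U$ be the $C^1$-open set of those $u$ for which some point has exactly one preimage under $\iota_u$. For $m\geq2$ consider the $C^1$-compact sets
$$\mathcal K_m=\{u:\|u\|_{C^{1,1/m}}\leq m,\ |u|\leq1-\tfrac1m\},\qquad\mathcal K'_m=\{u\in\mathcal K_m:\dist_{C^1}(u,\mathcal U^c)\geq\tfrac1m\}.$$
Let $\mathcal Y_m$ be the set of $g\in W^{1,p}$ for which \eqref{eq:graph} has a weak solution in $\mathcal K'_m$. Let $\mathcal Z_m$ be the set of $g$ that vanish a.e.\ on a minimal immersion $\iota_u$ with $u\in\mathcal K_m$.

If $g_i\to g$ in $W^{1,p}$ and $u_i\to u$ in $C^1$, then $g_i\circ\iota_{u_i}\to g\circ\iota_u$ in $L^1(S)$, by Lemma~\ref{lem:trace} and smooth approximation. So $\mathcal Y_m$ and $\mathcal Z_m$ are closed. By Baire's theorem it suffices to show that their complements are dense. For $\mathcal Z_m$, use the smooth functions that have $0$ as a regular value and no minimal component in their nodal set.

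\emph{Step 2: finitely many solutions.} We use a transversality argument as in \cite{Wh3}. Fix $q>n$, and regard the difference of the two sides of \eqref{eq:graph} as a $C^1$ map
$$(\mathcal U\cap W^{2,q}(S))\times C^2(N)\to L^q(S).$$
At a zero, its derivative in $u$ is a self-adjoint elliptic operator $\mathcal L$. A function annihilating the range of the full derivative lies in the kernel of $\mathcal L$. By varying $g$, we see that it vanishes on the non-empty open set of points that are the only preimage of their image. By unique continuation it vanishes identically. So the full derivative is onto.

By the Sard--Smale theorem \cite{Sm}, for a dense set of $g_0\in C^2(N)$ the operator $\mathcal L$ is invertible at every solution in $\mathcal U$. Fix such a $g_0$. By compactness and elliptic estimates, it has only finitely many solutions $u_1,\dots,u_l$ in $\mathcal K'_m$.

\emph{Step 3: destroying these solutions.} Pick points $x_i\in\iota_{u_i}(S)$. Let $\zeta\geq0$ be smooth, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. For $\tau>0$ put
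$$g_r=g_0+\frac\tau r\sum_{i=1}^l\zeta\Big(\frac{\dist(\cdot,x_i)}r\Big).$$
Since $p\leq\frac{n+1}2$, we have $\|g_r-g_0\|_{W^{1,p}}\leq C\tau r^{(n+1)/p-2}\leq C\tau$. It therefore suffices to show that, for fixed $\tau$, $g_r\notin\mathcal Y_m$ when $r$ is small.

Suppose that $v_r\in\mathcal K'_m$ solves \eqref{eq:graph} for $g_r$, along a sequence $r\to0$. Put $\alpha=1/m$ and $f_r=(g_r-g_0)\circ\iota_{v_r}$. Then $0\leq f_r\leq C/r$, and $f_r$ is supported in a bounded number of discs of radius $Cr$. On the double of each disc, $a(x,v_r,Dv_r)$ differs from a constant by $O(r^\alpha)$ in local coordinates. Testing \eqref{eq:graph} with cut-off functions at scale $r$ gives
\begin{equation}\label{eq:flux}
\int_Sf_r\leq Cr^{n-1+\alpha}.
\end{equation}
Hence a subsequence of $v_r$ converges in $C^1$ to a solution for $g_0$, that is, to some $u_i$.

The difference $w=v_r-u_i$ solves a linear equation $\mathcal L_rw=J(x,v_r)f_r$ in divergence form. The coefficients of $\mathcal L_r$ converge uniformly to those of the invertible operator $\mathcal L$ at $u_i$. So $\mathcal L_r:H^1\to H^{-1}$ has a uniformly bounded inverse. Take $t$ with $\frac n2<t<\frac{n+\alpha}2$. The De Giorgi--Moser estimate, together with \eqref{eq:flux} and $f_r\leq C/r$, gives
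$$\|w\|_{L^\infty}\leq C\|f_r\|_{L^t}\leq Cr^{-1+(n+\alpha)/t}=o(r).$$
Thus $\iota_{v_r}$ passes within distance $o(r)$ of $x_i$, and so $\int_Sf_r\geq c\tau r^{n-1}$. This contradicts \eqref{eq:flux}.
\end{proof}

\section{Appendix: index of notation and definitions}
\begin{itemize}
\item Flat set, sheet, quasi-embedded hypersurface: Definition~\ref{def:qe}.
\item $\cM$, $\cT$, pair of bounds, solution, $\bar g$, $\kappa$, $\Psi$: Section~\ref{preliminaries}.
\item Parity, controlled pair, blow-up, $\Omega^\pm$, tangent, simple and double points: Section~\ref{sub:blowups}.
\item Classical cone, $\cS$, $\Delta_\mu$, $\delta_0$: Section~\ref{sub:stable}.
\item Regular point, admissible set, approximable pair: start of Section~\ref{regularity}.
\item $e^\pm$, inward minimising and reducible blow-ups: Section~\ref{sub:reducible}.
\item $X_\ell$, $W$, $\cA$, $\cB$, $d(\ell)$, closest pair: Section~\ref{minmax}.
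\end{itemize}

\end{document}
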